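# Concentration of curvature at the break-down of two-dimensional water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider smooth two-dimensional gravity water waves of infinite depth, of arbitrary size and possibly overturning. We show that there is an absolute constant $\varepsilon_0>0$ with the following property. If the free surface $\Sigma_t$ is uniformly chord-arc on $[0,T)$ and its curvature satisfies
$$\sup_{t<T}\ \sup_{I\subset\Sigma_t,\ |I|\le r_0}\int_I|\kappa|\,ds\le\varepsilon_0$$
for some $r_0>0$, then the solution continues past $T$. No bound on the velocity or the pressure is assumed. Thus, unless the chord-arc condition fails, every singularity concentrates a fixed amount of total curvature on arcs of vanishing length.

## 1. Introduction

### 1.1. Presentation of the problem

Let an ideal fluid occupy the region $\Omega_t\subset\mathbb C$ below an asymptotically flat curve $\Sigma_t$. With gravity equal to one, its velocity $v$ and pressure $P$ satisfy
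$$\partial_tv+v\cdot\nabla v=-i-\nabla P,\quad \operatorname{div}v=\operatorname{curl}v=0\quad\text{in }\Omega_t,\qquad P=0\quad\text{on }\Sigma_t,\tag{1.1}$$
and $\Sigma_t$ is transported by $v$. In particular $\bar v$ is holomorphic in $\Omega_t$.

Let $z(t,\cdot)$ map the lower half-plane conformally onto $\Omega_t$. We denote the boundary variable by $\alpha$, set $Y=1/z_\alpha$, and write $D$ for the material derivative. By Wu [17] (see also [19, §2]), the motion of the surface is governed by
$$Dz=v,\qquad Dv=iA\bar Y-i,\qquad A(\alpha)=1+\frac1{2\pi}\int\frac{|v(\alpha')-v(\alpha)|^2}{(\alpha'-\alpha)^2}\,d\alpha'.\tag{1.2}$$
The Taylor coefficient is $a=-\partial P/\partial\mathbf n=A|Y|$.

By a *smooth solution* on $[0,T)$ we mean one for which $z-\alpha$ and $v$ belong to $C^1([0,T);H^n(\mathbb R))$ for every $n$, the map $z(t,\cdot)$ is an embedding of $\mathbb R$, and the conserved energy
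$$\frac12\int_{\Omega_t}|v|^2+\int_{\Omega_t\triangle\{\operatorname{Im}z<0\}}|\operatorname{Im}z|$$
is finite. The surface is *uniformly chord-arc* if the length of every arc of $\Sigma_t$, $t<T$, is at most a fixed multiple of the distance between its ends.

The system is invariant under the scaling
$$(t,\alpha,z,v)\mapsto(r^{-1/2}t,\ r^{-1}\alpha,\ r^{-1}z,\ r^{-1/2}v).\tag{1.3}$$
So is the total curvature $\int_I|\kappa|\,ds$ of an arc $I$.

### 1.2. Main result

Local well-posedness for large data is due to Wu [17]. Rougher data were treated by Alazard, Burq and Zuily [3] and by Hunter, Ifrim and Tataru [8]. We will use the following statement.

**Theorem 1.1** ([8, Theorem 1]). *Let $n\ge1$. The water-wave system is locally well-posed for data with $\inf|z_\alpha|>0$ and $\partial_\alpha^k(z_\alpha-1,\bar v)\in L^2\times\dot H^{1/2}$, $0\le k\le n$. The solution continues as long as*
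$$\|z_\alpha\|_{L^\infty}+\|Y\|_{L^\infty}+\||\partial_\alpha|^{1/2}v\|_{L^\infty\cap B^0_{\infty,2}}+\||\partial_\alpha|^{1/2}z_\alpha\|_{BMO}+\|v_\alpha\|_{BMO}$$
*stays bounded.*

Smooth solutions need not be global, since the surface can touch itself [4]. Craig and Wayne [6] asked how solutions break down, and in particular for an answer in geometric terms.

Wang and Zhang [15] proved a criterion for graphs over $\mathbb R^d$. It requires a bound on the mean curvature in $L^2\cap L^p$ with $p>2d$, a bound on the gradient of the surface velocity in $L^6_tL^\infty$, and a lower bound on $a$. Further criteria were obtained in [7, 16], and in [1, 19] for a class of waves with angled crests. The criterion of Ifrim, Pineau, Tataru and Taylor [10] asks, among other things, that the $C^{3/2}$ norm of the surface and the Lipschitz norm of $v$ be integrable in time. For two-dimensional waves that remain small, Ai, Ifrim and Tataru [2] lowered these to square integrable Besov norms of orders $5/4$ and $3/4$. All these criteria involve the velocity. They also involve norms which, at a fixed time, lie at least a quarter of a derivative above scaling.

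We prove a criterion that concerns only the shape of the surface and is at the level of scaling.

**Theorem 1.2.** *There is an absolute constant $\varepsilon_0>0$ such that the following holds. Consider a smooth solution of (1.1) on $[0,T)$, $T<\infty$, whose surface is uniformly chord-arc. Suppose that for some $r_0>0$,*
$$\int_I|\kappa|\,ds\le\varepsilon_0\quad\text{for all }t<T\text{ and all arcs }I\subset\Sigma_t\text{ with }|I|\le r_0.\tag{1.4}$$
*Then the solution extends smoothly beyond $T$.*

Equivalently, at a finite maximal time either the chord-arc constant is unbounded, or there are times $t_n\to T$ and arcs $I_n\subset\Sigma_{t_n}$ with $|I_n|\to0$ and $\int_{I_n}|\kappa|\,ds>\varepsilon_0$.

**Corollary 1.3.** *A smooth solution with uniformly chord-arc surface extends beyond $T$ in each of the following cases.*

1. *$\sup_{t<T}\|\kappa\|_{L^p(\Sigma_t)}<\infty$ for some $p\in(1,\infty]$.*
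2. *The tangent angles of $\Sigma_t$, $t<T$, have a common modulus of continuity in arc length, and either $\kappa$ has a bounded number of sign changes on unit arcs, or $\kappa$ is bounded from one side.*

Both conditions imply (1.4). In the first case this is Hölder's inequality. In the second, $\int_I|\kappa|\,ds$ is bounded by a multiple of $|I|$ plus a multiple of the oscillation of the angle on $I$.

**Remark 1.4.** The hypotheses of [15] bound the slope. Case 1 therefore contains the continuation statement of [15] for smooth two-dimensional waves, and lowers $p>2$ to the whole subcritical range $p>1$. Case 2 says that a chord-arc wave can break down only by losing the continuity of its tangent or by developing unboundedly many ripples.

**Remark 1.5.** We do not treat three-dimensional waves, and we do not construct solutions whose curvature concentrates. One step uses compactness, so $\varepsilon_0$ is not explicit.

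The mechanism is dispersion. A short wave packet spreads, and its total curvature grows as it does so. Hence (1.4), imposed over an interval of time, forces high frequencies to be small. We obtain in this way a gain of $1/12$ of a derivative over scaling. This is exactly the regularity at which we can prove the required dispersive estimate for the nonlinear flow, so a continuity argument closes.

Several tools come from earlier work. Our coordinate and normal form are large-amplitude, local counterparts of those in [18] and [8]. The idea of balancing derivatives between two low-frequency factors is from [2]. The interaction identity of Section 5 is that of [5, 13], with space and time exchanged. Its use together with density-flux identities and frequency envelopes follows Ifrim and Tataru [11, 12]; see [9] for three-dimensional gravity waves. The facts on conformal maps that we need can be found in [14].

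## 2. New formulation

We parametrize $\Sigma_t$ by the variable $x$ defined, up to a function of time, by
$$dx=\frac{d\alpha}{A|Y|^2}=\frac{ds}{a}.$$
Write $D=\partial_t+b\partial_x$, $\beta=b_x$ and $Z=z_x$. Then $Z=A\bar Y$, and (1.2) gives
$$Dz=v,\qquad Dv=iZ-i,\qquad DZ=v_x-\beta Z.\tag{2.1}$$
The tangent angle is $\theta=\arg Z$, and $|\kappa|\,ds=|\theta_x|\,dx$. Under (1.3), $x$ scales like $\alpha$, while $A,Y,Z$ are unchanged.

**Lemma 2.1.** *Fix a time and constants $v_0,Z_0$. Set*
$$\tilde v=v-v_0,\qquad\tilde Z=Z-Z_0,\qquad\mathcal E=2\tilde Z\bar v_x-2\tilde v\bar Z_x-\beta|Z|^2.$$
*Let $\Phi=\Psi'$, where $\Psi$ is holomorphic off a compact subset of $\mathbb C\setminus\overline{\Omega_t}$ and is $O(|z|^{-2})$ at infinity. Then*
$$\int\Phi(z)Z\bar{\tilde v}\,dx=0,\quad\int\Phi(z)(\tilde v\bar v_x+iZ\bar{\tilde Z})\,dx=0,\quad\int\Phi(z)\mathcal E\,dx=i\int\Phi'(z)\tilde v^2\bar v_x\,dx.\tag{2.2}$$

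**Proof.** The first identity is Cauchy's theorem. Choose a path $z_0$ with $z_0=0$, $\dot z_0=v_0$ and $\ddot z_0=iZ_0-i$ at the given time. At nearby times $\int\Psi(z-z_0)\,d\bar v=0$. Differentiating once and twice, we get
$$\int\Phi\tilde v\,d\bar v-i\int\Psi\,d\bar Z=0,\qquad\int(\Phi'\tilde v^2+i\Phi\tilde Z)\,d\bar v-2i\int\Phi\tilde v\,d\bar Z+\int\Psi\,d(D^2\bar v)=0.$$
Integrate the terms containing $\Psi$ by parts, and use $D^2\bar v=-i(\bar v_x-\beta\bar Z)$ and $\int\Phi\,d\bar v=0$. ∎

The next lemma is a form of Wu's expression for the time derivative of the Lagrangian Taylor coefficient.

**Lemma 2.2.** *With $\Delta g=g(\alpha')-g(\alpha)$,*
$$\pi A\beta(\alpha)=\int\Big(2\operatorname{Im}(\Delta Z\,\overline{\Delta v})+\operatorname{Re}\Big[(\Delta v)^2\frac{\bar v_x}{Z}(\alpha')\Big]\Big)\frac{d\alpha'}{(\alpha'-\alpha)^2}.\tag{2.3}$$

**Proof.** By (2.2) with rational $\Phi$, the $L^2$ function $Z^{-1}\big(\mathcal E+i\partial_x(\tilde v^2\bar v_x/Z)\big)$ is the trace of a Hardy function in $\Omega_t$. The last identity in (2.2) therefore holds also for $\Phi(z(w))=(w-\alpha-i\eta)^{-1}$, $\eta>0$.

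Take $v_0=v(\alpha)$ and $Z_0=Z(\alpha)$, take imaginary parts, and let $\eta\to0$. Since $|Z|^2dx=A\,d\alpha$, the term containing $\beta$ gives $\pi A\beta$. Finally, integrate by parts using $\operatorname{Im}(\tilde Z\,d\bar v-\tilde v\,d\bar Z)=d\operatorname{Im}(\tilde Z\bar{\tilde v})$. ∎

## 3. The estimates of the Taylor coefficient

From now on the hypotheses of Theorem 1.2 hold, with $\varepsilon_0$ small. Constants in $\lesssim$, $\sim$ and $O(\cdot)$ are absolute. Those in $\lesssim_*$ and $\sim_*$ may depend on the energy, the chord-arc constant and $r_0$.

### 3.1. The conformal map

**Lemma 3.1.** *There is $\rho_0>0$, independent of $t$, such that $|Y(\alpha-i\rho)|\sim_*1$ for $\rho\ge\rho_0$, and*
$$|\partial\log Y(\alpha-i\rho)|\lesssim\varepsilon_0/\rho+1/\rho_0\qquad(0<\rho\le\rho_0).$$

**Proof.** Every unit disc centered on $\Sigma_t$ contains discs of radius $\sim_*1$ on both sides of $\Sigma_t$. Hence the potential energy bounds $|\operatorname{Im}z|$ on $\Sigma_t$, and the harmonic function $\operatorname{Im}(z(w)-w)$ is bounded. It follows that $|z'(\alpha-i\rho)-1|\lesssim_*1/\rho$. By Koebe's distortion theorem, $|Y|$ is then bounded above and below beneath any fixed depth.

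The Riemann map of a chord-arc domain is quasisymmetric. We can therefore choose $\rho_0$ so that intervals of length $\rho_0$ are mapped to arcs of length at most $r_0$. Then $|\theta(\alpha+h)-\theta(\alpha)|\le\varepsilon_0(1+|h|/\rho_0)$. Since $\operatorname{Im}\log Y=-\theta$, the Schwarz formula gives $|\partial^2\log Y|\lesssim\varepsilon_0\rho^{-2}$ for $\rho\le\rho_0$. Integrate this from the depth $\rho_0$, where Koebe's theorem gives $|\partial\log Y|\lesssim1/\rho_0$. ∎

### 3.2. The continuity hypothesis

Let $\Delta_hg(x)=g(x+h)-g(x)$, and define
$$\mathcal N_1(t)=\sup_{x_0,\ 0<|h|\le1}\Big\|\frac{|\Delta_h\log Z|}{|h|^{7/12}}+\frac{|\Delta_hv_x|}{|h|^{1/12}|Z|}+\frac{|v_x|}{|Z|}\Big\|_{L^2(x_0-1,x_0+1)}.$$
Let $\mathcal N_r(t)$ be the same quantity for the state at time $t$ rescaled by (1.3). Until Section 7 we work at times when
$$\mathcal N_r(t)\le1,\qquad r|Z|\le\ell.\tag{3.1}$$
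Here $\ell$ is small, depending on the solution but not on $r$.

A *cell* is an $x$-interval of length comparable to $r$. By the Besov embeddings, for $|h|\lesssim r$,
$$|\Delta_h\log Z|\lesssim(|h|/r)^{1/12},\qquad|\Delta_hv|\lesssim r^{1/2}|Z|(|h|/r)^{7/12}.\tag{3.2}$$
Set $\varrho=rA|Y|^2$, so that $r|Z|=\varrho/|Y|$ and $r|Z|^2=A\varrho$.

For $\ell$ small, the chord-arc condition, (1.4) and (3.2) show that the surface is a single graph in the disc of radius $100r|Z|$ about any of its points. After rescaling, its $C^{1,1/12}$ norm has an absolute bound. By the Kellogg–Warschawski theorem, $\log Y$ is uniformly Hölder continuous at this scale, up to the boundary. Hence $|Z|,|Y|,A,\varrho$ vary by bounded factors on a cell, a cell has $\alpha$-length $\sim\varrho$, and $|Y(\alpha)|\sim|Y(\alpha-i\varrho)|$.

By Lemma 3.1, $\sup\varrho\to0$ as $\ell\to0$, and $r|Z|\lesssim_*\varrho^{1/2}$. Let primes denote values at a second point $\alpha'$, and put
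$$R=\varrho+|\alpha-\alpha'|\sim\varrho'+|\alpha-\alpha'|.$$
Integrating the bound of Lemma 3.1, we get
$$|Y'/Y|\lesssim\big(R^2/(\varrho\varrho')\big)^{1/100}.\tag{3.3}$$
When $R\ge\rho_0$, the constants that depend on the solution are absorbed because $\varrho/\rho_0$ is small.

**Lemma 3.2.** *We have*
$$A\lesssim A_\varrho:=1+\inf_{c\in\mathbb C}\int\frac{|v(\alpha'')-c|^2}{|\alpha''-\alpha|^2+\varrho^2}\,d\alpha'',\qquad\varrho'\lesssim\varrho^{1/4}R^{3/4}.\tag{3.4}$$
*After rescaling to $r=1$, there is an absolute $C$ such that*
$$|Z(x+h)|\lesssim\langle h\rangle^C|Z(x)|,\qquad|\Delta_hz|\gtrsim|Z(x)|\min(|h|,|h|^{1/5}).\tag{3.5}$$

**Proof.** Split the integral in (1.2) at distance $\eta\varrho$. The inequalities of Hardy and Sobolev give
$$A\le C_\eta A_\varrho+C\int_{|\alpha'-\alpha|<\eta\varrho}|v_\alpha|^2\,d\alpha'.$$
We have $|v_\alpha|^2d\alpha=A|v_x/Z|^2dx$. By (3.1) and the embedding $B^{1/12}_{2,\infty}\subset L^{7/3}$, the last term is $O(\eta^{1/7}A)$. It is absorbed for $\eta$ small.

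Apply the resulting bound at $\alpha'$, with $c=v(\alpha)$. This gives $A'\lesssim(R/\varrho')^2A$. Together with (3.3) we obtain $(\varrho'/R)^{3.02}\lesssim(\varrho/R)^{0.98}$, which completes (3.4).

By symmetry, $(\varrho/R)^4\lesssim\varrho'/R\lesssim(\varrho/R)^{1/4}$, and so $|Y'/Y|^{\pm1}\lesssim(R/\varrho)^{1/20}$. For $r=1$ we have $dx=d\alpha/\varrho$, whence
$$(R/\varrho)^{1/4}\lesssim\langle x-x'\rangle\lesssim(R/\varrho)^4.$$
The first bound in (3.5) follows from $|Z|=\varrho/|Y|$.

For $|h|\ge1$, the arc from $x$ to $x+h$ has length $\gtrsim|Z|(R/\varrho)^{19/20}\gtrsim|Z||h|^{19/80}$. If (1.4) applies to this arc, its chord is at least half its length. Otherwise its length divided by $|Z|$ exceeds $r_0/\ell$, and lowering the exponent to $1/5$ absorbs the chord-arc constant. The case $|h|\le1$ follows from (1.4) and (3.2). ∎

**Lemma 3.3.** *After rescaling to $r=1$,*
$$|\beta(x)|\lesssim1+\int_{|h|\le1}\Big(\frac{|\operatorname{Im}(\Delta_hZ\,\overline{\Delta_hv})|}{|Z|^2}+\frac{|\Delta_hv|^2|v_x(x+h)|}{|Z|^3}\Big)\frac{dh}{h^2}.\tag{3.6}$$
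*In particular $\|\beta\|_{L^2}\lesssim1$ on each cell, and $|Z|$ varies by a bounded factor along a particle trajectory in unit time.*

**Proof.** The region $|x'-x|\le1$ in (2.3) gives the integral in (3.6). For the rest, we claim that
$$\int_{|x'-x|>1}\frac{A'\varrho'}{(\alpha'-\alpha)^2}\,d\alpha'\lesssim A.\tag{3.7}$$
By (3.4), $\int\varrho'R^{-2}d\alpha'\lesssim1$ for every base point. Use this with the base points $\alpha$ and $\alpha''$, according as $|\alpha'-\alpha|$ is smaller or larger than $|\alpha''-\alpha|/2$. We find
$$\int_{|x'-x|>1}\frac{\varrho'\,d\alpha'}{(\alpha'-\alpha)^2(|\alpha''-\alpha'|^2+\varrho'^2)}\lesssim\frac1{(\alpha''-\alpha)^2}.$$
Now (3.7) follows from the first bound in (3.4) at $\alpha'$, with $c=v(\alpha)$.

Since $|Z'|^2=A'\varrho'$, the Cauchy–Schwarz inequality, (1.2) and (3.7) bound the far part of the quadratic term in (2.3) by $CA$. On each cell, $|v_x/Z|$ has bounded mean and $v$ oscillates by $O((A'\varrho')^{1/2})$. So the far part of the cubic term is at most
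$$C\int_{|x'-x|>1}\frac{|\Delta v|^2+A'\varrho'}{(\alpha'-\alpha)^2}\,d\alpha'\lesssim A.$$
This proves (3.6). The $L^2$ bound follows from (3.1), (3.2) and Minkowski's inequality. For the last assertion, integrate $D\log Z=v_x/Z-\beta$ against a unit bump centered on the trajectory. ∎

### 3.3. Two improvements

**Lemma 3.4.** *If $r$ is small enough, depending on $\ell$ and the solution, then (3.1) implies $r|Z|\le\ell/2$.*

**Proof.** In this proof constants may depend on $\ell$ and the solution. Everywhere $rA=(r|Z|)^2/\varrho\le C$. By (1.2) and the Poisson formula, $\bar v(\alpha)$ differs from its holomorphic extension at $\alpha-i\eta$ by at most $(2\eta A)^{1/2}$. The energy and Lemma 3.1 bound this interior value. Thus $|v|^2\le C_\eta+C\eta/r$ on $\Sigma_t$.

If $r|Z|\ge\ell/2$ at some point, then $\varrho$ and $rA$ are bounded below there. By (3.4),
$$r^{-1}\le C(1+\sup|v|^2)\le C_\eta+C\eta/r.$$
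This is false if we choose first $\eta$ and then $r$ small. ∎

**Lemma 3.5.** *For each $\eta>0$, the following holds if $\varepsilon_0$ is small in terms of $\eta$ alone and $\ell$ is small enough. If (3.1) holds on a closed time interval of length $r^{1/2}$, then on that interval*
$$|\Delta_hZ|+r^{-1/2}|\Delta_hv|\le\eta|Z|\qquad(|h|\le r).$$

**Proof.** Otherwise there is a sequence of counterexamples with $\varepsilon_0\to0$, $\ell/r_0\to0$ and $\sup\varrho/\rho_0\to0$, for which Lemmas 3.2 and 3.3 hold. Rescale to $r=1$ and let $x=0$ be a particle trajectory near the offending point. Divide $(Z,v)$ by a constant so that $|Z(t,0)|\sim1$, and set $\tilde v=v-v(t,0)$.

By (2.1), (3.2), (3.5) and Lemma 3.3, a subsequence of $(Z,\tilde v)$ converges locally uniformly in $(t,x)$, while $v_x$ and $\beta$ stay locally bounded in $L^2$. By (1.4), the limiting angle depends only on $t$. We pass to the limit in $D\theta=\operatorname{Im}(v_x/Z)$. It follows that, for almost every $t$, the normal component of the limit of $\tilde v$ is a linear function of arc length.

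Fix such a $t$ and put $\sigma=(\alpha'-\alpha)/\varrho$, where $\alpha$ corresponds to $x=0$. By Lemma 3.1 and the Hölder bound on $\log Y$, we have $Y(\alpha+\varrho\sigma)/Y(\alpha)\to1$ locally uniformly. So $\sigma$ is proportional to arc length in the limit. By (1.2), the functions $\bar{\tilde v}/\sigma$ are bounded in the Hardy space $H^2$ of the lower half-plane. Their weak limit, multiplied by $e^{i\theta(t)}$, has constant imaginary part. It therefore vanishes.

Thus $\tilde v\to0$. Passing to the limit in $D\tilde v=i(Z-Z(t,0))$, we get $Z-Z(t,0)\to0$ as well. This is a contradiction. ∎

## 4. Normal form

In Sections 4–6 we rescale to $r=1$. We use a large absolute constant $L$ and a small absolute constant $\delta$, chosen in this order. Implicit constants may depend on $L$ but not on $\delta$. Put $K=\delta^{-12}$.

The identities below are homogeneous in $(Z,v)$, and gravity cancels from them. Near a given point or trajectory we may therefore divide $(Z,v)$ by a constant and assume that $|Z|\sim1$.

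### 4.1. Frequency decomposition

Let $1=\sum P_j$, $j=1,2,4,\dots$, be a Littlewood–Paley decomposition in $x$ with real even symbols, supported in $j/2\le|\xi|\le2j$ for $j\ge2$. For $j\ge2$ define
$$|Z|f_j^0=j^{1/2}P_jv,\qquad|Z|f_j^1=iP_jZ,\qquad|Z|f_j^{n+2}=ij^{-1}\partial_x(|Z|f_j^n).$$
Set $u_j=|f_j^0|+|f_j^1|$ and $u_1=1$. Let $\chi_j(x)=j\langle jx\rangle^{-6/5}$ and $u_j^*=(\chi_j*u_j^2)^{1/2}$. By (3.1) and (3.5), on every cell,
$$j^{1/2}\|u_j\|_{L^2}\lesssim j^{-1/12}.\tag{4.1}$$
Bernstein's inequality gives $|f_j^n(x+h)|\lesssim\langle jh\rangle^{3/5}u_j^*(x)$. Here and below, the growth in (3.5) is absorbed by Schwartz kernels.

Fix $k\ge K$. Call $j$ *low* if $j\le k/L$, *high* if $j\ge Lk$, and *middle* otherwise. Write accordingly $v=v_\flat+v_\natural+v_\sharp$ (low, middle, high), and likewise for $Z$. Define
$$G_\flat=\sum_{\rm low}(j/k)^{2/5}u_j^*,\qquad H=\sum_{\rm high}(j/k)^{1/2}(\chi_k*u_j^2)^{1/2},$$
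$$U=k^{-10}+\sum_{\rm middle}u_j^*+\sum_{\rm high}\sup_h\langle kh\rangle^{-2}u_j(\cdot+h),$$
$$\Gamma=G_\flat+U,\quad G=G_\flat+H,\quad W=U+H,\quad Q=u_k^*+U\Gamma,\quad B=k^{-1/2}\chi_k*|\beta|.$$
These functions vary by bounded factors over distances $1/k$. We have $B\lesssim1$, and the others are $O(k^{-1/12})$. Also $Q\lesssim U$, and the last sum in $U$ is $O(H)$. Since $G_\flat\gtrsim k^{-2/5}$, errors of size $k^{-20}$ are $O(U\Gamma^3)$. We call such errors *negligible*.

In the rest of this section, except in the statement of Proposition 4.2, we rescale so that the frequency $k$ becomes $1$. The letter $k$ keeps its numerical value. In these units define
$$\Xi=\chi_1*\Big[\frac1{|Z|^2}\Big(\big|\partial|v_\natural|^2\big|+|\partial(v_\natural\partial\bar v_\natural)|+|Z_\natural\partial\bar v_\natural-v_\natural\partial\bar Z_\natural|+\int_{|h|\le k}|\operatorname{Im}(\Delta_hZ_\natural\overline{\Delta_hv_\natural})|\frac{dh}{h^2}\Big)\Big],$$
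$$F=U(B+\Xi)+G\Gamma W+W\Gamma^3.$$
Each expression in $\Xi$ vanishes on a linear plane wave.

### 4.2. Local form of the constraints

Fix $x$, normalize $|Z(x)|=1$, and take $v_0=v_\flat(x)$, $Z_0=Z_\flat(x)$ in Lemma 2.1. Then $|Z_0|\sim1$. Integrals are now taken in $h$, with the unknowns evaluated at $x+h$. Put $\tilde v_\flat=v_\flat-v_0$, $\tilde Z_\flat=Z_\flat-Z_0$ and $\tilde b=b(x+h)-b(x)$. Up to powers of $\langle h\rangle$, we have the following rules.

* **(R1)** $\tilde v_\flat,\tilde Z_\flat$ and their derivatives are $O(G_\flat)$. The functions $v_\natural,Z_\natural$ and their derivatives are $O(U)$. The functions $v_\sharp,Z_\sharp$ are $O(\min(U,H))$.
* **(R2)** In $L^1$ on unit intervals, $\partial v_\sharp=O(H)$ and $\beta=O(B)$. Hence $\tilde b=O(B)$.
* **(R3)** Let $v',v''\in\{\tilde v_\flat,v_\natural,v_\sharp\}$. Then $\int\psi\,v'\partial\bar v''$ is bounded by a weighted $W^{1,1}$ norm of $\psi$ times the product of the corresponding bounds $G_\flat$ or $U$.

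For (R3), expand in dyadic pieces and move the derivative off the piece of higher frequency.

A *test function* is an element $\psi$ of a fixed bounded set of Schwartz functions, with $\int\psi e^{i\xi h}dh$ supported in $[1/8,8]$. We start from supports in $[1/2,2]$, and will multiply by low factors only a bounded number of times. We fix $L$ so large that the supports stay in $[1/8,8]$. In particular, a test function annihilates each polynomial in low factors that occurs below.

Let $\zeta(h)=(z(x+h)-z(x))/Z_0$, and define $\zeta_\flat$ in the same way from $Z_\flat$. Put $\lambda=k^{1/30}$. By (3.2), $\zeta$ and $\zeta_\flat$ are within $1/4$ of $h$ for $|h|\le2\lambda$. Write
$$\psi[\zeta]=\vartheta(h/\lambda)\psi(\zeta(h)),$$
where $\vartheta\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. Taylor's formula, taken to a high fixed order in the second identity, gives
$$\psi[\zeta]-\psi[\zeta_\flat]=O(U),\qquad\psi[\zeta_\flat]=\psi+G_\flat\psi_1+O(k^{-20}).\tag{4.2}$$
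Here $\psi_1$ is a test function. The errors obey the same bounds after one differentiation, and decay rapidly in $h$.

**Lemma 4.1.** *Up to negligible errors, the identities (2.2) hold with $\psi[\zeta]$ and $Z_0^{-1}\psi'[\zeta]$ in place of $\Phi(z)$ and $\Phi'(z)$. Moreover,*
$$\Big|\int\psi\bar v\Big|+\Big|\int\psi\bar Z\Big|\lesssim U\Gamma,\qquad\Big|\int\psi\beta\Big|+\Big|\int\psi\mathcal E\Big|\lesssim UB+W\Gamma.\tag{4.3}$$

**Proof.** By (3.5), $|\zeta(h)|\ge c\max(\lambda,|h|^{1/5})$ for $|h|\ge\lambda$. In the $\zeta$-plane, the segment $S=i+[-c\lambda/2,c\lambda/2]$ therefore lies outside the fluid. Orient it from right to left, and apply Lemma 2.1 to
$$\frac{n!}{2\pi i}\int_S\frac{\psi^{(-n)}(w)}{(w-\zeta)^{n+1}}\,dw,$$
where $\psi^{(-n)}$ is the Schwartz primitive of order $n$. With the whole line in place of $S$, this integral equals $\psi(\zeta)$ for $\operatorname{Im}\zeta<1$. So for $|h|\le2\lambda$ it differs from $\psi(\zeta)$ by less than any power of $\lambda$. For $|h|\ge\lambda$ it is $O(|\zeta|^{-n-1})$. The same holds for its derivatives. Taking $n$ large proves the first assertion.

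In the first identity of (2.2), split $\bar{\tilde v}$ into its low part and the rest. In the first term replace $\zeta,Z$ by $\zeta_\flat,Z_\flat$. This costs $O(U\Gamma)$ and leaves a negligible integral, by (4.2). In the second term replace $\zeta,Z$ by $h,Z_0$. This costs $O(U\Gamma)$ and leaves $Z_0\int\psi\bar v$. The second identity gives the bound for $\int\psi\bar Z$ in the same way, with (R3) for the term $\tilde v\bar v_x$.

In the third identity, integrate $\tilde v\bar Z_x$ by parts. Then replace every function except $\beta$ by its low part. By (R1) and (R2),
$$\int\psi[\zeta_\flat]\,|Z_\flat|^2\beta=O(UB+W\Gamma).$$
Hence $|\int\psi\beta|\lesssim UB+W\Gamma+G_\flat|\int\psi_2\beta|$ for another test function $\psi_2$. After a fixed number of iterations the last term is negligible. The same replacements, together with this bound, estimate $\int\psi\mathcal E$. ∎

### 4.3. The good unknowns

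Let $P_k^+$ be the positive-frequency part of $P_k$. Define test functions $\phi_m$ by $(i\partial)^mP_k^+g(x)=\int\phi_m(h)g(x+h)\,dh$, and set
$$q_k^{2m}=\int\phi_m\,\tilde v\bar Z,\qquad q_k^{2m+1}=\int\phi_m\,(i\tilde Z\bar Z+\tilde v\bar v_x).$$

**Proposition 4.2.** *In the units $r=1$, wherever $|Z|\sim1$, we have for each fixed $n$*
$$q_k^n=|Z|\bar Z_\flat f_k^n+O(U\Gamma),\qquad|q_k^n|+k^{-1}|\partial_xq_k^n|\lesssim Q,\tag{4.4}$$
$$ik^{-1}\partial_xq_k^n=q_k^{n+2}+O(F),\qquad k^{-1/2}Dq_k^n=(1+\mathcal V_n)q_k^{n+1}+O(F),\tag{4.5}$$
*where $\mathcal V_n=O(U^2)$ is real. In (4.4), $P_k$ may be replaced by $P_k^+$ in the definition of $f_k^n$. Furthermore,*
$$|f_k^1|\lesssim k^{-1}\chi_k*|\theta_x|+W(\Gamma+W).\tag{4.6}$$

**Proof.** Write $\phi=\phi_m$ and drop the index $k$. The linear parts of $q^{2m}$ and $q^{2m+1}$ are $\bar Z_0\int\phi v$ and $i\bar Z_0\int\phi Z$. The quadratic parts are $O(U\Gamma)$ by (R1) and (R3), since products of two low factors are annihilated. The negative-frequency parts of $f^n$ are $O(U\Gamma)$ by (4.3).

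Differentiating in $x$ gives $i\partial_xq^n=q^{n+2}$, except for the terms where the derivative falls on $v_0$ or $Z_0$. These multiply $\int\phi\bar Z$ or $\int\phi\bar v_x$, so they are $O(G_\flat U\Gamma)$. This proves (4.4) and the first part of (4.5).

*The material derivative.* For any $g$,
$$D\int\phi g=\int\phi\,(Dg+\beta g)+\int\phi'\tilde b\,g.$$
The same formula for the low-pass kernel gives $Dv_0=iZ_0-i+O(B)$ and $DZ_0=\partial_xv_0+O(B)$. These $O(B)$ terms again multiply $\int\phi\bar Z$ or $\int\phi\bar v_x$, and contribute $O(UB)$.

Consider $\int\phi'\tilde bg$, where $g$ is the integrand defining $q^n$. The part of $g$ that contains a middle or high factor contributes $O(UB)$, by (R1)–(R3). The remaining part $g_\flat$ satisfies $\phi'g_\flat=G_\flat\psi'$ for a test function $\psi$. Its contribution is $-G_\flat\int\psi\beta$, which is $O(F)$ by (4.3).

From (2.1) we now obtain $Dq^{2m}=q^{2m+1}+O(F)$ and
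$$Dq^{2m+1}=i\int\phi\big[(v_x-\partial_xv_0-\beta Z)\bar Z+2\tilde Z\bar v_x-\tilde v\bar Z_x\big]+O(F)=i\partial_xq^{2m}+i\int\phi\,\mathcal E+O(F).$$
By Lemma 4.1, up to a negligible error,
$$i\int\phi\,\mathcal E=i\int(\phi-\phi[\zeta_\flat])\mathcal E+i\int(\phi[\zeta_\flat]-\phi[\zeta])\mathcal E-Z_0^{-1}\int\phi'[\zeta]\,\tilde v^2\bar v_x.$$

The first term is $O(F)$ by (4.2) and (4.3).

In the second term the kernel is $O(U)$. The part $\beta|Z|^2$ of $\mathcal E$ gives $O(UB)$, and the part with two middle factors gives $O(U\Xi)$. In the other parts we integrate $\tilde v\bar Z_x$ by parts and obtain $O(UG\Gamma)$.

In the third term, three low factors give $O(U\Gamma^3)$ by (4.2). Every other product with a factor that is not middle gives $O(G\Gamma W)$. For three middle factors we replace $\phi'[\zeta]$ by $\phi'$, at the cost $O(U^3\Gamma)$. By the definition of $\Xi$,
$$(v_\natural\partial\bar v_\natural)(x+h)=i\operatorname{Im}(v_\natural\partial\bar v_\natural)(x)+O(\langle h\rangle^C\Xi).$$
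The third term therefore equals
$$\mathcal V\,\bar Z_0\,i\partial_x\!\int\phi v+O(F)=\mathcal Vq^{2m+2}+O(F),\qquad\mathcal V=\frac{\operatorname{Im}(v_\natural\partial\bar v_\natural)}{|Z_0|^2}.$$
This proves (4.5), with $\mathcal V_n=\mathcal V$ for odd $n$ and $\mathcal V_n=0$ for even $n$.

*The curvature.* Take $\psi$ with $\psi'=-\phi_0$. Since $|Z|^2\theta_x=\operatorname{Im}(\bar ZZ_x)$,
$$\int\psi|Z|^2\theta_x=\frac1{2i}\big(\bar Z_0P_k^+Z-Z_0P_k^+\bar Z\big)+\int\psi\operatorname{Im}(\bar{\tilde Z}Z_x).$$
In the last integral, products of two low pieces drop out. In the other products we move the derivative off the piece of higher frequency. The Cauchy–Schwarz inequality then bounds their sum by $CW(\Gamma+W)$. With (4.3), this gives (4.6). ∎

## 5. Bilinear estimates

### 5.1. Statement

Let (3.1) hold on a compact time interval $J$ with $|J|\le\delta^6$. Define
$$\|g\|_{q,p}=\sup_X\|g\|_{L^q(J;L^p(|x-X(t)|\le1))},$$
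where $X$ runs over the particle trajectories.

The letter $\mathcal K$ denotes convolution with any even probability density that is nonincreasing in $|x|$. Such operators are averages of means over centered intervals, and their class is closed under composition. By Lemma 3.3, the set $|x-X(t)|\le s$, $t\in J$, is covered by $O(1+s)$ unit tubes around trajectories. Hence the operators $\mathcal K$ are uniformly bounded in the norms $\|\cdot\|_{q,p}$.

Let $c_j=\min(j^{-1/12},Mj^{-2})$ with $1\le M\le\infty$, and suppose that
$$j^{1/2}\|u_j\|_{\infty,2}\lesssim c_j\quad\text{for all }j.\tag{5.1}$$
For $M=\infty$ this is (4.1). No constant below depends on $M$. For the functions attached to $k\ge K$, (5.1) gives
$$k^{1/2}\|W\|_{\infty,2}+\|W\|_{\infty,\infty}\lesssim c_k\le\delta.\tag{5.2}$$

For $2\le j\le k$ introduce the null forms
$$N_{jk}^{nn'}(x,h)=(j/k)^{1/2}f_j^{n+1}(x+h)\overline{f_k^{n'}(x)}+f_j^n(x+h)\overline{f_k^{n'+1}(x)},$$
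and put $\mathcal M_{jk}=c_j^2c_k^2j^{-1/2}k^{-1}$. We use two kinds of probability measures $\nu$. For the Dirac mass at $h_0$ we set $[\nu]_j=\langle jh_0\rangle$. For the uniform measure on $[-s,s]$, $0<s\le2$, we set $[\nu]_j=1$.

**Proposition 5.1.** *There is an absolute constant $\Lambda$ such that, for $\delta$ small and $n,n'\in\{0,1\}$,*
$$\Big\|\int|N_{jk}^{nn'}(\cdot,h)|^2\,d\nu(h)\Big\|_{1,1}\le\Lambda[\nu]_j\mathcal M_{jk}.\tag{5.3}$$

The left side is always $O(|J|c_j^2c_k^2/k)$. This proves (5.3) when $j\le K$, and for Dirac masses with $|h_0|\ge1$.

The solution is smooth and $c_j\ge j^{-2}$. So the best constant in (5.3) depends continuously on the right endpoint of $J$, and it vanishes when $J$ is a point. We may therefore assume (5.3) with $2\Lambda$. In §5.2 and §5.3, implicit constants may depend on $\Lambda$.

### 5.2. The estimates of the error terms

The function $|Z|f_j^{n+2}$ is the convolution of $|Z|f_j^n$ with a Schwartz kernel at scale $1/j$, and this kernel does not depend on $n$. Hence (5.3) for Dirac masses extends, up to a constant, to all fixed $n,n'$.

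**Lemma 5.2.** *We have*
$$\|u_j^*\|_{6,\infty}\lesssim c_jj^{-1/12},\qquad\|\Xi\|_{2,2}\lesssim c_k^2k^{-3/4},\tag{5.4}$$
$$\|\mathcal Ku_j^2\cdot\mathcal K'u_k^2\|_{1,1}\lesssim c_j^2c_k^2\max(j,K)^{-1/2}k^{-1}\qquad(j\le k/L).\tag{5.5}$$

**Proof.** Let $g=|Z|f_j^n$ with $n\in\{0,1\}$. Then $\partial_x|g|^2=2j|Z|^2\operatorname{Im}N_{jj}^{n+1,n}(\cdot,0)$. On a unit interval,
$$\|g\|_{L^\infty}^3\lesssim\|g\|_{L^2}\|\partial_x|g|^2\|_{L^2}+\|g\|_{L^2}^3.$$
Squaring and integrating in time gives the first bound. It is trivial for $j=1$.

For $\Xi$, use the units of its definition, and put $g^0=v_\natural$, $g^1=iZ_\natural$, $g^{n+2}=i\partial g^n$. The expression $\mathsf N^{nn'}=g^{n+1}\bar g^{n'}+g^n\bar g^{n'+1}$, with the two factors taken at nearby points, is a bounded combination of null forms of middle frequency and their conjugates. At equal points,
$$\partial(g^n\bar g^{n'})=-i(\mathsf N^{n+1,n'}-\mathsf N^{n,n'+1}),\qquad Z_\natural\partial\bar v_\natural-v_\natural\partial\bar Z_\natural=\mathsf N^{02}.$$
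Also $\operatorname{Im}(\Delta_hZ_\natural\overline{\Delta_hv_\natural})$ is a combination of four translated forms $\mathsf N^{00}$. For $|h|\le1$ it is a double integral over $[0,h]^2$ of translated forms $\mathsf N^{22}$. Since $\int\min(h^2,|h|^{1/2})h^{-2}dh<\infty$, the second bound follows from (5.3).

For $j\le K$, (5.5) follows from $|J|\le K^{-1/2}$. For $j>K$, let $\mathcal X$ be the supremum of its left side over $\mathcal K,\mathcal K'$. Use $u_k^2\lesssim\chi_k*(|f_k^1|^2+|f_k^2|^2)$. The parts of the kernels outside $[-1,1]$ contribute $O(c_j^2c_k^2/(jk))$. In what remains we move both convolutions onto $u_j^2$, obtaining an average of uniform measures $\nu$. Finally,
$$|f_j^n(x+h)f_k^{n'+1}(x)|\le|N_{jk}^{nn'}(x,h)|+C(j/k)^{1/2}u_j^*(x+h)u_k(x).$$
Thus $\mathcal X\le C(\Lambda+1)\mathcal M_{jk}+C\mathcal X/L$, with $C$ independent of $L$ and $\Lambda$. The last term is absorbed. ∎

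Set $\Theta=\sum_{j\le k/L^2}(j/k)^{1/4}u_j^*$, and write $g^{\mathcal K}=(\mathcal Kg^2)^{1/2}$. Summing (5.4) over frequencies and using Hölder's inequality in time, we get
$$\|U\|_{6,\infty}\lesssim c_kk^{-1/12},\qquad\|\Gamma\|_{2,\infty}+\|\Gamma\|_{3,\infty}\lesssim\delta k^{-1/6}.\tag{5.6}$$
Summing (5.5), we get
$$\|u_k^*G^{\mathcal K}\|_{2,2}\lesssim c_kk^{-5/6},\qquad\|W\Theta^{\mathcal K}\|_{2,2}\lesssim\delta c_kk^{-3/4}.\tag{5.7}$$
Here we used
$$\sum_{j\le k}(j/k)^{2/5}j^{-1/3}\lesssim k^{-1/3},\qquad\sum_{j>k/L}c_j\lesssim c_k,\qquad\sum_jc_j\min(1,j/K)^{1/4}\lesssim\delta.$$
Letting $\mathcal K$ tend to the identity, we see that (5.7) also holds without $\mathcal K$.

**Lemma 5.3.** *We have $B\lesssim\Xi+\chi_k*(\Theta^2+H^2+G\Gamma+\Gamma^3)$.*

**Proof.** We expand (3.6) in dyadic pieces. The constant term contributes $k^{-1/2}\lesssim\Theta^2$. Put $H_1=\sum_{\rm high}(j/k)^{1/4}u_j^*$, so that $\chi_k*H_1^2\lesssim H^2$.

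For the quadratic term,
$$\int_{|h|\le1}|\Delta_hP_jv||\Delta_hP_{j'}Z|\frac{dh}{h^2}\lesssim\min(j,j')^{2/5}\max(j,j')^{1/10}u_j^*u_{j'}^*.$$
This is the Cauchy–Schwarz inequality, with the weights $|h|^{-14/5},|h|^{-6/5}$ if $j\le j'$, and $h^{-2},h^{-2}$ otherwise. The part with two middle factors is included in $\Xi$. The other pairs sum to at most
$$Ck^{1/2}\big[(\Theta+G_\flat+H_1)^2+U(G_\flat+H_1)\big].$$

In the cubic term, split the factor $\Delta_hv$ into its middle part and the rest. For the rest, use $\|v_x\|_{L^2}\lesssim1$ on a cell, together with
$$\Big(\int_{|h|\le1}|\Delta_hP_jv|^4h^{-4}dh\Big)^{1/4}\lesssim j^{1/4}u_j^*.$$
This gives $Ck^{1/2}(\Theta+G_\flat+H_1)^2$. By (R1) and (R2), the middle part gives $Ck^{1/2}\chi_k*(U^2(\Gamma+H))$. It remains to convolve with $\chi_k$, recalling that $U$ varies slowly at the scale $1/k$. ∎

**Lemma 5.4.** *We have*
$$k^{1/2}\|QF\|_{1,1}+\|Q^2\beta\|_{1,1}+\|Q^2\mathcal K|\beta|\|_{1,1}\lesssim\delta c_k^2/k.$$

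**Proof.** Since $Q\lesssim U$ and $Q$ varies slowly, it suffices to bound $QU\mathcal K(B+\Xi)$, $QG\Gamma W$ and $QW\Gamma^3$ by $C\delta c_k^2k^{-3/2}$ in $\|\cdot\|_{1,1}$.

Insert Lemma 5.3 and $Q=u_k^*+U\Gamma$, and use the Cauchy–Schwarz inequality inside the convolutions. Recall that $U\le\min(\Gamma,W)$, $G_\flat\le\Gamma$ and $H\le W$. Up to averaging of individual factors, every resulting term has one of the forms
$$(W\Theta)^2,\qquad\Xi\,\Gamma W,\qquad(u_k^*G)\,\Gamma W,\qquad W^2\Gamma^3.$$
The first is bounded by (5.7). In the next two, the first factor is $O(c_kk^{-5/6})$ in $\|\cdot\|_{2,2}$, while $\|\Gamma\|_{2,\infty}\|W\|_{\infty,2}\lesssim\delta c_kk^{-2/3}$. The last is at most $\|W\|_{\infty,2}^2\|\Gamma\|_{3,\infty}^3\lesssim\delta^3c_k^2k^{-3/2}$. ∎

### 5.3. The interaction identity

Fix a trajectory $X$ and normalize $|Z|\sim1$ near it. Let $\omega(x-X(t))$ be a smooth cutoff, equal to $1$ within distance $3$ of $X$ and supported within distance $4$. For $k\ge K$ and $n\in\{0,1\}$, write $q,q',q''$ for $q_k^n,q_k^{n+1},q_k^{n+2}$. Define real densities by
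$$\mathsf m_k=\omega^2|q|^2,\qquad\mathsf p_k+i\mathsf a_k=\omega^2\bar qq',$$
$$\mathsf e_k=\omega^2(|q'|^2-\operatorname{Re}\bar qq''),\qquad\mathsf d_k=\omega^2(|q'|^2+\operatorname{Re}\bar qq'').$$

**Lemma 5.5.** *We have*
$$\begin{aligned}D\mathsf m_k&=2k^{1/2}\mathsf p_k+S_k,&D\mathsf p_k&=k^{1/2}\big(\mathsf d_k+O(\omega^2U^4)\big)+S_k,\\ D\mathsf a_k&=\tfrac12k^{-1/2}\partial_x\mathsf m_k+S_k,&D\mathsf e_k&=k^{-1/2}\partial_x\mathsf a_k+S_k.\end{aligned}\tag{5.8}$$
*Here $S_k$ stands for various functions with $\|S_k\|_{L^1(J\times\mathbb R)}\lesssim\delta c_k^2/k$ and $\|S_k\|_{L^\infty}\lesssim k^{1/2}c_k^2$.*

**Proof.** If $F=\mathcal V=0$ and $\omega=1$, these identities follow directly from (4.5). The errors $O(k^{1/2}QF)$ are covered by Lemma 5.4. Derivatives of $\omega$ give $O(Q^2)$, which is admissible because $|J|\le\delta$.

Since $\mathcal V$ is real, in the equations for $\mathsf m,\mathsf a,\mathsf e$ it multiplies only
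$$\operatorname{Re}\bar qq',\qquad\operatorname{Im}\bar qq'',\qquad\operatorname{Re}\bar q'q'',\qquad\operatorname{Re}\bar q\,q_k^{n+3}.$$
By (4.4), each of these is bounded by a sum of null forms $|N_{kk}(\cdot,0)|$ plus $O(U^2\Gamma)$. The resulting terms are estimated like $\Xi\Gamma W$ and $W^2\Gamma^3$ above. The $L^\infty$ bound follows from (5.2). ∎

**Proof of Proposition 5.1.** Let $K\le j\le k$, and let $\nu$ be supported in $[-2,2]$. We use the index $n$ in the densities at frequency $j$, and $n'$ at frequency $k$. Subscripts on $U,\Gamma,Q$ indicate the frequency. Put $\sigma=(j/k)^{1/2}$ and
$$\langle g_1,g_2\rangle=\iint g_1(x+h)g_2(x)\,dx\,d\nu(h),\qquad[g_1,g_2]=\iiint_{x'<x+h}g_1(x')g_2(x)\,dx'dx\,d\nu(h).$$
Then $[\partial g_1,g_2]=\langle g_1,g_2\rangle=-[g_1,\partial g_2]$. Consider
$$\mathcal I=2j^{1/2}\big([\mathsf a_j,\mathsf e_k]-\sigma[\mathsf e_j,\mathsf a_k]\big)+k^{-1/2}\big(\langle\mathsf m_j,\mathsf p_k\rangle+\sigma\langle\mathsf p_j,\mathsf m_k\rangle\big).$$
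By (5.2), $|\mathcal I|\le C_0\mathcal M_{jk}$ with $C_0$ independent of $\Lambda$. By (5.8), the principal part of $d\mathcal I/dt$ is
$$\langle\mathsf m_j,\mathsf e_k+\mathsf d_k\rangle+\sigma^2\langle\mathsf e_j+\mathsf d_j,\mathsf m_k\rangle+4\sigma\big(\langle\mathsf p_j,\mathsf p_k\rangle-\langle\mathsf a_j,\mathsf a_k\rangle\big).$$
This equals
$$2\iint\big|\sigma(\omega q_j^{n+1})(x+h)\overline{(\omega q_k^{n'})(x)}+(\omega q_j^n)(x+h)\overline{(\omega q_k^{n'+1})(x)}\big|^2dx\,d\nu.\tag{5.9}$$
We estimate the time integrals of the errors. All of them are supported near $X$.

*Terms of order six.* By (5.2) and (5.6),
$$\int_J\big(\langle U_j^2\Gamma_j^2,U_k^2\rangle+\langle U_j^2,U_k^2\Gamma_k^2\rangle\big)\,dt\lesssim\delta^2\mathcal M_{jk}.$$
This covers the terms $O(U^4)$ in (5.8). By (4.4), it also allows us to replace $q$ by $|Z|\bar Z_\flat f$ in (5.9). The coefficients then factor out, leaving a quantity comparable to $|N_{jk}^{nn'}|^2$ where $\omega=1$. The same estimate and (5.3) give $\|\mathsf p_k\|_{L^2}\lesssim c_k^2k^{-3/4}$.

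*Sources in the square brackets.* We use $\partial_tg+\partial_x(bg)=Dg+\beta g$. The sources $S$ and the terms containing $\beta$ contribute $O(\delta\mathcal M_{jk})$, by Lemmas 5.4 and 5.5 and by (5.2).

*Sources in the angle brackets.* We use the conservative form only in the second factor. Pairing $L^1$ with $L^\infty$ gives $O(\delta\mathcal M_{jk})$ for all these terms except $k^{-1/2}\langle S_j,\mathsf p_k\rangle$. By interpolation, $\|S_j\|_{L^2}\lesssim\delta^{1/2}c_j^2j^{-1/4}$. So this last term contributes at most
$$C\delta^{1/2}c_j^2c_k^2j^{-1/4}k^{-5/4}\le C\delta^{1/2}\mathcal M_{jk}.$$

*Transport.* The two factors are transported with different velocities. Since $|\partial_x\mathsf m_j|+|\partial_x\mathsf p_j|\lesssim jQ_j^2$, the resulting error in either bracket is at most
$$Cj^{1/2}\iiint|b(x+h)-b(x)|\,Q_j^2(x+h)Q_k^2(x)\,dx\,d\nu\,dt.$$
Use $\|Q_j\|_{\infty,2}^2\lesssim c_j^2/j$ if $\nu$ is uniform, and $Q_j\lesssim c_j$ if $\nu$ is a Dirac mass. In both cases,
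$$\int|b(x+h)-b(x)|\,Q_j^2(x+h)\,d\nu\lesssim[\nu]_j\,j^{-1}c_j^2\,\mathcal K|\beta|(x)$$
for a suitable $\mathcal K$. By Lemma 5.4 the error is $O(\delta[\nu]_j\mathcal M_{jk})$.

We have proved (5.3) with the constant $C_1+C(\Lambda)\delta^{1/2}$, where $C_1$ does not depend on $\Lambda$. Choose $\Lambda=2C_1$, and then $\delta$ small. ∎

## 6. Energy estimates

We keep the setting of Section 5. All its estimates now hold with absolute constants.

**Proposition 6.1.** *For $k\ge K$ and $t,t'\in J$,*
$$k\|\omega u_k(t)\|_{L^2}^2\lesssim k\|\omega u_k(t')\|_{L^2}^2+\delta c_k^2.\tag{6.1}$$
*If moreover $|J|=\delta^6$ and $k\ge K^2$, then*
$$k\|\omega u_k(t)\|_{L^2}^2\lesssim(\delta+\varepsilon_0/\delta)\,k^{-1/6}.\tag{6.2}$$

**Proof.** Take $n=0$ in the densities, and put $g=k^{1/2}\omega\bar Z_\flat P_k^+v$. By (4.4) and (5.2),
$$-\operatorname{Re}\int\omega^2\bar q_k^0q_k^2\,dx=-k^{-1}\int\bar g\,i\partial_xg\,dx+O(\delta c_k^2/k).$$
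Up to a negligible error, $g$ has spectrum in $[k/4,4k]$. Hence, modulo $O(\delta c_k^2/k)$,
$$\int\mathsf e_k\,dx=E_1+E_0,\qquad\int\mathsf d_k\,dx=E_1-E_0,\qquad\text{where }E_n\sim\|\omega f_k^n\|_{L^2}^2.$$
By (5.8) and Lemma 5.4, $\int\mathsf e_k\,dx$ varies by $O(\delta c_k^2/k)$ on $J$. This proves (6.1).

Now let $|J|=\delta^6$ and $k\ge K^2$, so that $|J|k^{1/2}\ge1/\delta$. Integrating the equation for $\mathsf p_k$, we see that the mean of $\int\mathsf d_k\,dx$ over $J$ is $O(\delta c_k^2/k)$. Thus $E_0$ and $E_1$ have the same mean up to this error. Averaging (6.1) in $t'$, we obtain
$$k\|\omega u_k(t)\|_{L^2}^2\lesssim\frac k{|J|}\int_J\|\omega f_k^1\|_{L^2}^2\,dt'+\delta c_k^2.$$

By (1.4), each cell carries total curvature at most $\varepsilon_0$. Multiply (4.6) by $\omega^2|f_k^1|$ and integrate. This gives
$$k\|\omega f_k^1\|_{L^2}^2\lesssim\varepsilon_0\|\omega f_k^1\|_{L^\infty}+\delta c_k^2.$$
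By (5.4), the mean of $\|\omega f_k^1\|_{L^\infty}$ over $J$ is at most $C|J|^{-1/6}c_kk^{-1/12}\le C\delta^{-1}k^{-1/6}$. This proves (6.2). ∎

## 7. Proof of Theorem 1.2

We fix the absolute constants in the order $L$, $\Lambda$, $\delta$, $\eta$, $\varepsilon_0$. Here $\eta$ is small in terms of $\delta$, and $\varepsilon_0\le\delta^2$ is small enough for Lemma 3.5. Given a solution, we then choose $\ell$, and finally $r$.

### 7.1. Closing the continuity argument

The solution is smooth on $[0,T/2]$. We can therefore take $r$ so small that Lemma 3.4 applies, $r^{1/2}\le T/2$, and
$$\mathcal N_r(t)\le\tfrac12,\qquad r|Z|\le\ell/2\tag{7.1}$$
on $[0,T/2]$. Both $\mathcal N_r(t)$ and $\sup|Z(t)|$ are continuous in $t$. To obtain (3.1) on $[0,T)$, it is thus enough to show that (3.1) on $[0,t_1]$, with $t_1\ge T/2$, implies (7.1) at $t_1$.

The second bound in (7.1) is Lemma 3.4. For the first, rescale to $r=1$. Apply (6.2) with $M=\infty$, on the interval of length $\delta^6$ that ends at the given time. At that time, on every cell,
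$$\|u_k\|_{L^2}\lesssim\delta^{1/2}k^{-7/12}\qquad(k\ge K^2).$$
Lemma 3.5 and (3.5) give $|\Delta_hZ|+|\Delta_hv|\lesssim\eta\langle h\rangle^C|Z|$ for all $h$. For $\eta$ small, the same bound on $u_k$ therefore holds for $2\le k<K^2$. Likewise, the first two derivatives of $P_1Z$ and $P_1v$ are $O(\delta|Z|)$.

Summing over frequencies, we find $\mathcal N_r(t_1)\lesssim\delta^{1/2}$. For $\delta$ small this gives (7.1).

### 7.2. Propagation of regularity

Now $r$ is fixed and (3.1) holds up to time $T$. Rescale to $r=1$, and let $T$ denote the rescaled final time. Let $J=[t_0,t_1]$ with $t_0=T-\delta^6<t_1<T$, and set
$$M=1+\sup_kk^{5/2}\|u_k\|_{\infty,2}.$$
This number is finite because the solution is smooth on $J$, and (5.1) holds with this $M$. Using (6.1) for $k\ge K$ and (4.1) for $k<K$, we obtain
$$M\le C(t_0)+C\delta^{1/2}M,$$
where $C(t_0)$ depends on the solution at time $t_0$ but not on $t_1$. Hence $M$ stays bounded as $t_1\to T$.

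It follows that $Z_x/Z$ and $v_x/Z$ are bounded on $[t_0,T)$. By (3.6), so is $\beta$. From $D\log Z=v_x/Z-\beta$ we see that $|Z|$ is bounded above and below. Then $Dv=iZ-i$ bounds $v$, and the curvature $|\theta_x|/|Z|$ is bounded as well.

By Lemma 3.1 and the Kellogg–Warschawski theorem, $z_\alpha$ and $Y$ are bounded in $C^{3/4}$. Finally, $v_\alpha=v_x/(ZY)$ is bounded. All the norms in Theorem 1.1 are therefore bounded on $[0,T)$, and the solution continues beyond $T$ with all its regularity. The chord-arc bound passes to the limit at time $T$, so the surface remains embedded for a short time afterwards. ∎

## References

[1] S. Agrawal, *Uniform in gravity estimates for 2D water waves*, arXiv:2301.04599.

[2] A. Ai, M. Ifrim and D. Tataru, *Two dimensional gravity waves at low regularity I: energy estimates*, arXiv:1910.05323.

[3] T. Alazard, N. Burq and C. Zuily, *On the Cauchy problem for gravity water waves*, Invent. Math. 198 (2014).

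[4] A. Castro, D. Córdoba, C. Fefferman, F. Gancedo and J. Gómez-Serrano, *Finite time singularities for the free boundary incompressible Euler equations*, Ann. of Math. 178 (2013).

[5] J. Colliander, M. Grillakis and N. Tzirakis, *Tensor products and correlation estimates with applications to nonlinear Schrödinger equations*, Comm. Pure Appl. Math. 62 (2009).

[6] W. Craig and C. E. Wayne, *Mathematical aspects of surface water waves*, Russian Math. Surveys 62 (2007).

[7] T. de Poyferré, *Blow-up conditions for gravity water-waves*, arXiv:1407.6881.

[8] J. K. Hunter, M. Ifrim and D. Tataru, *Two dimensional water waves in holomorphic coordinates*, Comm. Math. Phys. 346 (2016); arXiv:1401.1252.

[9] M. Ifrim, B. Pineau and D. Tataru, *Rough global solutions for 3D gravity waves with nonlocalized data*, arXiv:2611.36584.

[10] M. Ifrim, B. Pineau, D. Tataru and M. A. Taylor, *Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations*, arXiv:2309.05625.

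[11] M. Ifrim and D. Tataru, *Global solutions for 1D cubic defocusing dispersive equations: Part I*, arXiv:2205.12212.

[12] M. Ifrim and D. Tataru, *Global solutions for 1D cubic dispersive equations, Part III: the quasilinear Schrödinger flow*, arXiv:2306.00570.

[13] F. Planchon and L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).

[14] Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*, Springer, 1992.

[15] C. Wang and Z. Zhang, *Break-down criterion for the water-wave equation*, arXiv:1303.6029.

[16] C. Wang, Z. Zhang, W. Zhao and Y. Zheng, *Local well-posedness and break-down criterion of the incompressible Euler equations with free boundary*, arXiv:1507.02478.

[17] S. Wu, *Well-posedness in Sobolev spaces of the full water wave problem in 2-D*, Invent. Math. 130 (1997).

[18] S. Wu, *Almost global wellposedness of the 2-D full water wave problem*, Invent. Math. 177 (2009).

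[19] S. Wu, *Wellposedness of the 2D full water wave equation in a regime that allows for non-$C^1$ interfaces*, arXiv:1803.08560.
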